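# Upper bounds for regularized determinants on three-manifolds

Claude

*Autonomous unpublished manuscript*

A Riemannian metric on a closed manifold $M$ gives a Laplace operator $\Delta$ and a regularized determinant $\det'(\Delta)$. Gillet and Soulé [7] conjectured that the corresponding determinants on a holomorphic bundle stay bounded above as the hermitian metric varies. They ended their paper by suggesting analogues on real manifolds, and treated the circle. We show that in dimension three there are upper bounds which hold even when the Riemannian metric and the manifold vary, and that they control the topology.

Our main result is a finiteness theorem. *For every $\varepsilon>0$, only finitely many closed orientable prime three-manifolds carry a metric of volume one with $\det'(\Delta)\ge\varepsilon$.* No assumption is made on curvature, diameter or injectivity radius.

It rests on two sharp inequalities. Among all positive operators $\Delta+V$ on all closed connected three-manifolds, the conformal Laplacian of the round sphere has the largest determinant. On a hyperbolic manifold, whatever the metric and the potential, the determinant is at most $\exp(-\mathrm{Vol}/6\pi)$, where $\mathrm{Vol}$ is the hyperbolic volume.

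The results are stated in the first paragraph. The second expresses the variation of the determinant through the constant term of the Green function. In the next two we bound this term by a positive mass theorem for $\Delta+\mu$. The sharp inequalities follow in §5. In §6 we show that a large determinant forces a Sobolev inequality, and in §7 the Ricci flow turns this into finiteness. The last paragraph returns to the question of Gillet and Soulé.

## 1. Statement of the results.

**1.1.** Throughout, $(M,g)$ is a closed connected Riemannian three-manifold, $R$ is its scalar curvature, $\Delta=d^*d$, and $L=\Delta+R/8$. A *positive operator* is an operator $P=\Delta+V$, with $V$ smooth and real, whose eigenvalues are positive. We put
$$\det(P)=\exp(-\zeta_P'(0)),\qquad Y(P)=\inf_{f\neq0}\ \langle Pf,f\rangle/\|f\|_6^2 .$$
In $\det'(\Delta)$ the zero eigenvalue is omitted.

If $\psi>0$, then $f\mapsto\psi^{-5}P(\psi f)$ is a positive operator for the metric $\psi^4g$, with the same Sobolev constant $Y$. It also has the same determinant, because the conformal variation is given by the constant term of the local heat expansion, which vanishes in odd dimension [16].

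We may therefore replace $g$ by a Yamabe minimizer $\hat g$ in its conformal class [9], scaled so that $R=6k$ with $k\in\{-1,0,1\}$. Let $\hat v$ be its volume.

- If $k=0$ we take $\hat v=1$.
- If $k=1$ then $\hat v\le2\pi^2$, with equality only for the round sphere (Aubin, Schoen, Obata; see [9]).
- For orientable $M$, let $\mathrm{Vol}(M)$ be the total volume of the hyperbolic pieces in its geometric decomposition. By Perelman ([18] §8, [8] §93), every metric with $R\ge-6$ has volume at least $\mathrm{Vol}(M)$.

When $M$ is hyperbolic and $g$ is any metric, $\det^{(2)}(\Delta)$ denotes the $L^2$-determinant. It is defined using the heat kernel of the universal cover, integrated over a fundamental domain. It does not change when $g$ is rescaled.

**1.2. Remarks on earlier work**

**1.2.1.** For line bundles on $\mathbb P^1$, the conjecture of [7] was proved by Fang [6], and in sharp form by Berman [2]. For surfaces with varying metric, Osgood, Phillips and Sarnak [15] showed that constant curvature maximizes $\det'(\Delta)$ in each conformal class at fixed area.

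In dimension three, Richardson [20] showed that the round sphere is a local maximum of $\det'(\Delta)$ in its conformal class at fixed volume. Okikiolu [14] extended this to all deformations, and to $\det(L)$; see also [11]. These three-dimensional results are local.

**1.2.2.** The comparison theorem of §3 uses Witten's spinor method [21], with a potential term in the spirit of [4]. Green functions under scalar curvature bounds have been studied through their level sets in [13] and [1] for $\Delta$, and in [10] for $\Delta+3k/4$. Lemma 1 is a continuous version of a result of Dellacherie, Martínez and San Martín on Hadamard powers of potential matrices [5]. The link between Sobolev inequalities and noncollapsing under the Ricci flow goes back to [17] and [22].

**1.3. Results**

On the round sphere one has (see [19])
$$\log\det(L)=c_0:=\frac{\log2}{4}-\frac{3\zeta(3)}{8\pi^2}=0.1276\ldots$$

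**Theorem 1.** *Let $P$ be a positive operator on $(M,g)$.*

*i) We have $\log\det(P)\le c_0$. Equality holds if and only if $(M,g)$ is conformal to the round sphere and $P=L$.*

*ii) If $M$ is orientable and has no metric of positive scalar curvature, then*
$$\log\det(P)\le-\mathrm{Vol}(M)/6\pi .$$
*The constant $1/6\pi$ is optimal.*

*iii) If $M$ is orientable and hyperbolic, every metric $g$ on $M$ satisfies*
$$\log{\det}^{(2)}(\Delta)\le-\mathrm{Vol}(M)/6\pi,$$
*with equality if and only if $g$ has constant curvature.*

**Theorem 2.** *For every $\varepsilon>0$ there are a finite set $\mathcal M$ of closed three-manifolds and an integer $n$ with the following property. Assume that $M$ is orientable, and that either*
$${\det}'(\Delta)\ge\varepsilon\,\mathrm{vol}(M,g)^{2/3}$$
*or $\det(P)\ge\varepsilon$ for some positive operator $P$ on $(M,g)$. Then $M$ is the connected sum of one element of $\mathcal M$, of copies of $S^2\times S^1$, and of space forms $S^3/\Gamma$ with $|\Gamma|\le n$.*

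*In particular, only finitely many prime manifolds occur as summands of such an $M$.*

The proof does not bound the number of summands of the last two kinds.

## 2. The constant term of the Green function.

**2.1.** Let $G_P>0$ be the Green kernel of a positive operator, and $r=d(x,y)$. By Hadamard's construction, near the diagonal $4\pi G_P=U_0/r+U_1$, with $U_0,U_1$ smooth and $U_0=1+O(r^2)$. We define a smooth function $m_P$ by
$$4\pi G_P(x,y)=\frac1r-m_P(x)+O(r).$$
It increases with the potential. If $p_t$ is the heat kernel, then
$$-m_P(x)/4\pi=\int_0^\infty\big(p_t(x,x)-(4\pi t)^{-3/2}\big)\,dt .$$
This is the value at $s=1$ of the analytically continued diagonal kernel of $P^{-s}$. Hence, as long as $P+tW$ is positive,
$$\frac d{dt}\log\det(P+tW)=-\frac1{4\pi}\int m_{P+tW}\,W, \tag{1}$$
$$\frac{d^2}{dt^2}\log\det(P+tW)=-\mathrm{Tr}\big((P+tW)^{-1}W\big)^2 . \tag{2}$$
In particular $\log\det$ is strictly concave in the potential.

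**2.2.** Fix $\mu>0$ and let $G=G_{\Delta+\mu}$.

**Lemma 1.** *There is a smooth function $\nu_\mu\ge0$ such that $\int G(x,y)^2\nu_\mu(x)\,dx=1$ for all $y$.*

*Proof.* The operator $K$ with kernel $G(x,y)^2$ is a symmetric elliptic pseudodifferential operator of order $-1$. It is injective, since $\langle Kf,f\rangle$ is the squared Hilbert–Schmidt norm of $(\Delta+\mu)^{-1/2}f(\Delta+\mu)^{-1/2}$. So $K$ is invertible on $C^\infty(M)$, and we put $\nu_\mu=K^{-1}1$.

Away from the diagonal, $(\Delta_y+\mu)G^2=-2|\nabla_yG|^2-\mu G^2$. If $x$ is a critical point of $f$, Green's formula applied to $f-f(x)=O(r^2)$ gives
$$K(\Delta+\mu)f(x)=\mu f(x)\int G^2dy+\int(2|\nabla_yG|^2+\mu G^2)(f(x)-f(y))\,dy .$$
This is negative at a negative minimum of $f$. Any smooth $\varphi\ge0$ is therefore of the form $K(\Delta+\mu)f$ with $f\ge0$. Then $\int\nu_\mu\varphi=\mu\int f\ge0$. q.e.d.

**2.3. Proposition 1.** *For every positive operator $P$ and every smooth $f>0$,*
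$$\int\nu_\mu f^2\,(m_P-m_{\Delta+\mu})\le4\pi\,\langle(P-\mu)f,f\rangle .$$

*Proof.* Fix $x$, and assume first that $f(x)=1$. The function $w=fG(x,\cdot)-G_P(x,\cdot)$ is bounded, with $\nabla w=O(1/r)$ and $\partial_rw=O(1)$. Its mean on small spheres around $x$ tends to $(m_P-m_{\Delta+\mu})(x)/4\pi$.

We integrate by parts outside a ball around $x$ and let its radius tend to zero. This gives
$$\int fG\,Pw=\int G^2\big(|\nabla f|^2+(V-\mu)f^2\big),\qquad \int G_P\,Pw=\frac{(m_P-m_{\Delta+\mu})(x)}{4\pi}.$$
In the first formula the boundary term $\oint G^2f\,\partial_rf$ tends to zero, because its leading part is odd.

The difference of these two numbers is the value of the quadratic form of $P$ at $w\in H^1$, so it is nonnegative. By homogeneity we get, for any $f>0$,
$$f(x)^2(m_P-m_{\Delta+\mu})(x)\le4\pi\int G(x,y)^2\big(|\nabla f|^2+(V-\mu)f^2\big)\,dy .$$
Now integrate against $\nu_\mu(x)\,dx$. q.e.d.

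## 3. A positive mass theorem for $\Delta+\mu$.

**3.1.** On the simply connected space of curvature $k=-1,0,1$, the function $m_{\Delta+\mu}$ is, respectively, the constant
$$\kappa(\mu)=\sqrt{\mu+1},\qquad\sqrt\mu,\qquad\omega\coth\pi\omega\quad(\omega^2=\mu-1).$$
Put $(\mu_0,\kappa_0)=(0,1)$, $(0,0)$, $(3/4,0)$ in these three cases. Then $\kappa$ is an increasing bijection from $]\mu_0,\infty[$ onto $]\kappa_0,\infty[$, and
$$\kappa^2-\kappa_0^2\le\mu\le\kappa^2+1. \tag{3}$$

**Proposition 2.** *If $R\ge6k$ and $\mu>\mu_0$, then $m_{\Delta+\mu}\le\kappa(\mu)$ everywhere on $M$.*

The proof uses three functions of a variable $u>0$, which are constructed in §4. A dot denotes $d/du$.

**Lemma 2.** *Let $k=\pm1$, $\mu>\mu_0$ and $\kappa=\kappa(\mu)$. There are piecewise smooth functions $\psi_+,\psi_-,\eta$ on $]0,\infty[$, with $\psi_\pm$ positive and $C^1$ and $\eta$ continuous, which have the following properties.*

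*i) For all $u>0$ and $\xi\ge0$, the numbers*
$$Q_\pm=\frac32k+\frac38\eta^2-2\,\frac{\mu u\dot\psi_\pm+\xi^2\ddot\psi_\pm}{\psi_\pm},\qquad Q_0=\frac\xi2\,\psi_+\psi_-\frac d{du}\Big(\frac\eta{\psi_+\psi_-}\Big)$$
*satisfy $Q_\pm\ge0$ and $Q_+Q_-\ge Q_0^2$.*

*ii) As $u\to\infty$,*
$$\frac{\dot\psi_+}{\psi_+}=\frac1u-\frac\kappa{2u^2}+O(u^{-3}),\qquad\frac{\dot\psi_-}{\psi_-}=\frac1{4u}+O(u^{-3/2}),\qquad\eta=\sqrt{2\kappa u}+O(1).$$

**3.2.** We now prove Proposition 2. By rescaling and passing to the limit, we may assume $k=\pm1$ and $R>6k$. Passing to a finite cover can only increase $m_{\Delta+\mu}$, so we may also assume that $M$ is orientable, hence spin.

Let $D$ be the Dirac operator. We use real scalar products of spinors, and $e_i^2=-1$. For a spinor $A$, let $N_A$ be the vector field with components $\langle\nabla_iA+e_iDA,A\rangle$. The Lichnerowicz formula reads
$$\mathrm{div}\,N_A=|\nabla A|^2-|DA|^2+\tfrac R4|A|^2 .$$
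Given $\psi>0$, let $X=2\nabla\log\psi$. Expanding the inequality
$$\sum_i\big|\nabla_iA+\tfrac13e_iDA-(X_i+\tfrac13e_iX)A\big|^2\ge0,$$
we obtain
$$\mathrm{div}\,(N_A-|A|^2X)\ge-\frac23\,|\psi^{-1}D(\psi A)|^2+\Big(\frac R4+\frac{2\Delta\psi}\psi\Big)|A|^2. \tag{4}$$

Fix $x\in M$, let $m=m_{\Delta+\mu}(x)$, and compose $\psi_\pm$ and $\eta$ with $u=4\pi G_{\Delta+\mu}(x,\cdot)$. For a pair of spinors $\Phi=(A,B)$ on $M\setminus\{x\}$ put
$$\mathcal D\Phi=\Big(\psi_-^{-1}D(\psi_-A)+\tfrac34\eta B,\ \ \psi_+^{-1}D(\psi_+B)-\tfrac34\eta A\Big),$$
$$J_\Phi=N_A+N_B-2|A|^2\nabla\log\psi_--2|B|^2\nabla\log\psi_+-\eta\sum_i\langle e_iA,B\rangle e_i .$$
The last sum has divergence $\langle DA,B\rangle-\langle A,DB\rangle$. Also $\Delta\psi_\pm=-\mu u\dot\psi_\pm-|\nabla u|^2\ddot\psi_\pm$. We apply (4) twice and complete the squares. With $\xi=|\nabla u|$ this gives
$$\mathrm{div}\,J_\Phi\ge-\tfrac23|\mathcal D\Phi|^2+\tfrac{R-6k}4|\Phi|^2+Q_-|A|^2+Q_+|B|^2-2|Q_0||A||B| .$$
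By Lemma 2 i), therefore,
$$\mathrm{div}\,J_\Phi\ge-\tfrac23|\mathcal D\Phi|^2+\tfrac{R-6k}4|\Phi|^2 . \tag{5}$$
For smooth $\Phi$ the field $J_\Phi$ is locally Lipschitz. Inequality (5) holds almost everywhere, since $\Delta u\ne0$ forces the level sets of $u$ to have measure zero.

**3.3.** Let $r=d(x,\cdot)$ and $n=\nabla r$. By Lemma 2 ii),
$$\begin{gathered}\nabla\log\psi_+=-\Big(\frac1r+m-\frac\kappa2\Big)n+O(r),\\ \nabla\log\psi_-=-\frac n{4r}+O(r^{-1/2}),\qquad\eta=\sqrt{\frac{2\kappa}r}+O(1).\end{gathered} \tag{6}$$
By Hardy's inequality, $\mathcal D:H^1\to L^2$ is bounded. We claim that it is an isomorphism.

Smooth pairs vanishing near $x$ are dense in $H^1$. Integrating (5) thus shows that $\mathcal D$ is injective. It remains to see that it is Fredholm of index zero.

On $\mathbb R^3$ we have $D=n(\partial_r+(1-\mathcal K)/r)$, where $\mathcal K$ is self-adjoint on the unit sphere with spectrum $\mathbb Z\setminus\{0\}$. For $0\le t\le1$,
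$$(D-tn/r)(r^{-1/2}f)=r^{-3/2}\,n\,(r\partial_r+\tfrac12-t-\mathcal K)f,\qquad|\tfrac12-t-\mathcal K|\ge\tfrac12 .$$
For compactly supported $A$ it follows that $\|A/r\|_2\le2\|(D-tn/r)A\|_2$. Hence
$$\|\nabla A\|_2=\|DA\|_2\le3\|(D-tn/r)A\|_2 .$$

On $M$, with $n/r$ cut off away from $x$, the operators $D-tn/r$ are therefore semi-Fredholm for $0\le t\le1$. They all have the index of $D$, which is zero. By (6), $\mathcal D$ differs by a compact operator from the direct sum of those with $t=1/4$ and $t=1$. This proves the claim.

**3.4.** Let $\chi$ be a unit spinor near $x$, parallel along the geodesics issuing from $x$. Choose $\Phi_0$ smooth on $M\setminus\{x\}$ and equal near $x$ to
$$\big(\sqrt{2\kappa/r}\ \chi,\ \ r^{-1}n\chi\big).$$
By (6) the leading terms of $\mathcal D\Phi_0$ cancel, and $\mathcal D\Phi_0=O(1/r)$ is in $L^2$.

For this pair, $\langle N_A,n\rangle=O(1)$ and $\langle N_B,n\rangle=-2r^{-3}+O(1/r)$. Using (6) again,
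$$r^2\langle J_{\Phi_0},n\rangle\longrightarrow\kappa+(2m-\kappa)-2\kappa=2(m-\kappa)\qquad(r\to0).$$
If $\Phi_1$ is smooth and vanishes near $x$, integrating (5) for $\Phi_0+\Phi_1$ gives
$$8\pi(m-\kappa)\le\tfrac23\|\mathcal D(\Phi_0+\Phi_1)\|_2^2 .$$
By §3.3 the right-hand side can be made arbitrarily small. Hence $m\le\kappa$. q.e.d.

## 4. Proof of Lemma 2.

**4.1.** In this paragraph $r$ is the radial variable of the model space, and a prime denotes $d/dr$. Let
$$s=\sin r,\qquad\tau_+=2\sin(r/2),\qquad\tau_-=\cos(r/2)$$
if $k=1$, and take the corresponding hyperbolic functions if $k=-1$. Put $c=s'/s$ and $c_\pm=2\tau_\pm'/\tau_\pm=c\pm1/s$. Then $c_+c_-=-k$, $c_+\tau_+^2=2s$ and $c_-\tau_-^2=-ks/2$.

Let $\phi=1/r-\kappa+O(r)$ be $4\pi$ times the model Green function. It is decreasing and satisfies $\phi''+2c\phi'=\mu\phi$. We view functions of $r$ as functions of $u=\phi(r)$. Set
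$$p=-\phi'/\phi,\qquad q=\mu/p,\qquad\sigma=s(q-p+2c),\qquad X_\pm=2\phi^2p\,(1\pm\sigma).$$
The equation for $\phi$ gives $p'=-p\sigma/s$ and $\sigma'=\sigma(c+p+q)-2/s$. From these,
$$\Big(\frac{\phi(1\pm\sigma)}{\tau_\pm^2}\Big)'=-\frac\phi{\tau_\pm^2}\big(q(1\mp\sigma)+3c_\pm\big). \tag{7}$$

We shall choose positive functions $F_\pm$ such that
$$F_\pm'=-X_\pm/\tau_\pm^2,\qquad4F_++kF_-=4\phi^2p\sigma/s. \tag{8}$$
The second condition only ties together the constants of integration, since both sides have derivative $-8\phi^2p(1+s'\sigma)/s^2$. With $a_\pm^2=\tau_\pm^2F_\pm$, it says that
$$\gamma:=X_+-2c_+a_+^2=X_--2c_-a_-^2 .$$
We define
$$\psi_\pm=F_\pm^{1/4},\qquad\eta=\frac\gamma{a_+a_-},\qquad\theta_\pm=\frac{u\dot\psi_\pm}{\psi_\pm}=\frac{X_\pm}{4pa_\pm^2}.$$

As $r\to0$ we have $p=1/r+\kappa+O(r)$ and $\sigma=1-\kappa r+O(r^2)$. Therefore
$$F_+=r^{-4}(1-2\kappa r+O(r^2)),\qquad F_-=2\kappa/r+O(|\log r|),\qquad\gamma=2\kappa r^{-2}+O(1/r).$$
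This gives ii).

For i), write $\xi=w|\phi'|$ and put
$$e_\pm=\frac38\frac{X_\pm^2}{a_\pm^2}-\frac q2X_\mp-\frac34c_\pm(X_++X_-).$$
Since $\dot F_\pm=2\phi(1\pm\sigma)/\tau_\pm^2$, formula (7) gives
$$-2a_\pm^2\,\phi'^2\,\ddot\psi_\pm/\psi_\pm=e_\pm. \tag{9}$$
Next,
$$\gamma^2+4ka_+^2a_-^2=\gamma^2-(X_+-\gamma)(X_--\gamma)=X_\pm^2-2c_\pm a_\pm^2(X_++X_-),$$
so that
$$a_\pm^2\big(\tfrac32k+\tfrac38\eta^2-2\mu\theta_\pm\big)=e_\mp. \tag{10}$$
Finally, (7) yields $\gamma'-c\gamma=s(X_+/s)'+2c_+X_+=\phi^2p\,(6\sigma/s-4q-6c)$. Hence
$$a_+a_-\psi_+\psi_-\Big(\frac\eta{\psi_+\psi_-}\Big)'=\gamma'-c\gamma+\frac34\gamma\Big(\frac{X_+}{a_+^2}+\frac{X_-}{a_-^2}\Big)=2(e_++e_-). \tag{11}$$
From (9), (10) and (11) we get
$$a_\pm^2Q_\pm=e_\mp+e_\pm w^2,\qquad a_+^2a_-^2(Q_+Q_--Q_0^2)=e_+e_-(1-w^2)^2 .$$
Moreover, by (10), $e_+/a_-^2-e_-/a_+^2=2\mu(\theta_+-\theta_-)$. So i) holds on the range of $\phi$ as soon as
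$$e_-\ge0\qquad\text{and}\qquad\theta_+\ge\theta_- . \tag{12}$$

**4.2.** Assume $k=-1$. Then $\phi=e^{-\kappa r}/s$ takes all positive values, $p=\kappa+c$, and $X_\pm=2\phi^2(\kappa+c_\pm)$. We take $F_\pm(\infty)=0$.

The ratio $F_+'/F_-'$ decreases with $r$. Hence $F_+/F_-\le F_+'/F_-'$, which means $\theta_+\ge\theta_-$.

Let $t=c_-=\tanh(r/2)$ and $I=-F_-'$. The inequality $e_-\ge0$ means $I/F_-\ge T$, where
$$T=\frac43\Big(\frac{2\mu+\frac32(1-t^2)}{\kappa+t}+3t-q\Big)\le\frac43(2\kappa+t-q).$$
Since $q\ge\max(0,\kappa-c)\ge(\kappa-c)/2$ and $2c=t+1/t$, we have
$$T\le T_0:=2\kappa+\frac{5t}3+\frac1{3t}.$$
Now $\kappa>1$ and $t'=(1-t^2)/2$, so
$$-\frac{I'}I\ge2\kappa+\frac1t+\frac{5t}2-\frac12,\qquad\frac{T_0'}{T_0}\ge-\frac{t'}t .$$
Therefore
$$-\frac{I'}I+\frac{T_0'}{T_0}-T_0\ge\frac1{6t}+\frac{4t}3-\frac12>0 .$$
This says that $-(I/T_0)'\ge I$. Integrating from $r$ to $\infty$ gives $F_-\le I/T_0$, and (12) is proved.

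**4.3.** Assume $k=1$, and put $b=\mu-3/4>0$. Conditions (12) are unchanged when $\phi$ is multiplied by a constant and $F_\pm$ by its square. So we normalize
$$\phi=y/s,\qquad y=\omega^{-1}\sinh\omega(\pi-r),\qquad\phi(\pi)=1 .$$
Let $z=\cos^2(r/2)$, $x=z/(1-z)$ and $\partial=(1-z)\,d/dz$, so that $\partial x=1+x$. In the rest of §4, "at $0$" means at $z=0$, that is at $r=\pi$.

Put $h=\partial\phi/\phi=p\tan(r/2)>0$ and $j=-\partial h$. Then $1-\sigma=2zj/h$, and
$$\Theta:=\partial F_-=4\phi^2j,\qquad4\dot F_+/\dot F_-=(1+x)(h/j-z). \tag{13}$$
The equation for $\phi$ becomes $x(h^2-j-h/2)+3h/2=\mu$. Thus $h(0)=2\mu/3$ and, after differentiation,
$$x\,\partial j=(1+x)(h^2-h/2)-j\,(5/2+x/2+2hx). \tag{14}$$

Write $\Omega=(1-z)\phi^2=y^2/4z=1+z\,\Xi$. From $y'^2-\omega^2y^2=1$ we get $p'=y^{-2}-s^{-2}$, and then
$$\Theta=\frac{s\phi^2(p+sp')}{z^2}=\frac1{z^2}\Big(1-\frac{yy'}s-\frac{y^2}{2z}\Big)=\frac{d\,\Xi}{dz}.$$
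Since $\cosh2\omega(\pi-r)={}_2F_1(2i\omega,-2i\omega;\frac12;z)$, we have
$$\Omega=\sum\alpha_nz^n,\qquad\Theta=\sum(n+1)\alpha_{n+2}z^n,\qquad\alpha_0=1,\quad\frac{\alpha_{n+1}}{\alpha_n}=\frac{n(n+2)+4b}{(n+2)(n+3/2)} .$$
In particular $\Xi(0)=4b/3$ and $\Theta(0)=32\mu b/45$. We choose
$$F_+(0)=\frac1{4\theta_0},\qquad F_-(0)=\frac{4b}{15\theta_0},\qquad\theta_0=\frac{\mu+3}{5\mu}.$$
Then (8) holds and $\theta_\pm(0)=\theta_0$.

**4.4.** Let $\ell=\partial\Theta/\Theta$. We claim that
$$\ell>0,\qquad\partial\ell\le0,\qquad\ell\le2h+\tfrac13,\qquad j\le\tfrac25h^2-\tfrac1{10}h. \tag{15}$$

For a series $f=\sum f_nz^n$ with positive coefficients we have $\partial f=\sum\lambda_n(f)f_nz^n$, where $\lambda_n(f)=(n+1)f_{n+1}/f_n-n$. Here
$$\lambda_n(\Theta)=\frac{n+8}{2n+7}+\frac{4b(n+2)}{(n+4)(n+7/2)},\qquad\lambda_n(\Omega)=-\frac n{2n+3}+\frac{4b(n+1)}{(n+2)(n+3/2)} .$$
Both sequences decrease, and $0<\lambda_n(\Theta)\le\lambda_n(\Omega)+4/3$. A quotient of two series with positive coefficients decreases when the quotient of their coefficients does. This gives the first two claims.

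Let $f$ be a series with $\lambda_n(f)=\lambda_n(\Omega)+4/3$. By the same rule $\Theta/f$ decreases, so $\ell\le\partial f/f$. As $f_n/\Omega_n$ increases and $\lambda_n(\Omega)$ decreases, Chebyshev's sum inequality gives
$$\partial f/f\le\partial\Omega/\Omega+4/3=2h+1/3 .$$

For the last claim let $Z=j-\frac25h^2+\frac1{10}h$. By (14), $Z(0)=-h(0)/10<0$, and at any zero of $Z$
$$x\,\partial Z=-\frac h4-\frac{xh}{25}(12h^2-22h+11)<0 .$$
So $Z$ stays negative, and (15) is proved.

**4.5.** We deduce (12). The function $\frac{15}{14}\Theta-\ell F_-$ increases, by (15). It is positive at $0$, where $\Theta/F_-=8(\mu+3)/15$ and $\ell=(4\mu+5)/7$. Hence $\Theta/F_-\ge14\ell/15$, and
$$\partial\log\dot\psi_-=\ell-\frac34\frac\Theta{F_-}-\Big(h-\frac jh\Big)\le\frac3{10}\Big(2h+\frac13\Big)-\Big(\frac35h+\frac1{10}\Big)=0 .$$
By (9), $e_-\ge0$.

Since $\partial(\phi^2)=z\Theta+(1+\Xi)/(1-z)$, formula (13) gives
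$$4\dot F_+/\dot F_-=x+2(1+x)(1+\Xi)/\partial\Xi>0 .$$
Applying $\partial$ to this function we find $2(1+x)K/\partial\Xi$, where
$$K=\tfrac32\partial\Xi-(1+\Xi)(\ell-2).$$
We have $K(0)=\frac{4\mu}3(\frac{8b}{35}+\frac67)>0$ and $\partial K\ge\frac12(\ell+1)\partial\Xi>0$. So $\dot F_+/\dot F_-$ increases with $z$. It equals $F_+/F_-$ at $0$, hence is at least $F_+/F_-$ everywhere. This is $\theta_+\ge\theta_-$.

**4.6.** It remains to treat the values $u<\phi(\pi)=1$. The functions $\psi_\pm$ and
$$\eta=\big(F_-+\tfrac z2\,dF_-/dz\big)/\sqrt{F_+F_-}$$
are smooth in $u$ down to $u=1$, where $\eta^2=16b/15$.

For $u\le1$ let $l=1-\theta_0+\theta_0u$. Extend $\psi_\pm$ continuously by multiples of $l$, and $\eta$ by a multiple of $l^2$. Then $\psi_\pm$ is $C^1$ and $Q_0=0$. Since $\mu(1-\theta_0)=4b/5$,
$$Q_\pm=2b\Big(\frac{l^4}5+\frac4{5l}-1\Big)\ge0$$
by the inequality of arithmetic and geometric means. q.e.d.

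## 5. Proof of Theorem 1.

**5.1.** From here to §7.1 we work with the metric $\hat g$. Propositions 1 and 2 give, for $\mu>\mu_0$,
$$\int\nu_\mu f^2\,(m_P-\kappa(\mu))\le4\pi\,\langle(P-\mu)f,f\rangle. \tag{16}$$
By (1), this provides directions in which the potential can be raised without losing too much of the determinant. We follow them until the heat expansion takes over.

As $R=6k$, the heat kernel of $\Delta$ on the diagonal is $(4\pi t)^{-3/2}e^{kt}(1+O(t^2))$ for small $t$. So, when $\mu\to\infty$,
$$\log\det(\Delta+\mu)=-\frac{\hat v}{6\pi}(\mu-k)^{3/2}+o(1),\qquad m_{\Delta+\mu}=\sqrt{\mu-k}+O(\mu^{-3/2}). \tag{17}$$
Put
$$E_k=\lim_{\mu\to\infty}\Big(\frac1{4\pi}\int_{\mu_0}^\mu\kappa(t)\,dt-\frac{(\mu-k)^{3/2}}{6\pi}\Big).$$
Then $E_{-1}=-1/6\pi$ and $E_0=0$. By (1) and (17) on the round sphere, $E_1=c_0/2\pi^2$.

Consider a subdivision $\kappa_0<\kappa_1<\kappa_2<\cdots$ tending to infinity. Write $\kappa_j=\kappa(\mu_j)$ and $\nu_j=\nu_{\mu_j}$. Since $\kappa_0\mu_0=0$, the number
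$$\epsilon=\kappa_1\mu_1+\sum_{j\ge2}(\kappa_j-\kappa_{j-1})(\mu_j-\mu_{j-1})$$
can be made arbitrarily small by refining the subdivision.

**Lemma 3.** *Let $P=\Delta+V$ be positive. Let $\beta_j$, $j\ge1$, be real numbers, almost all zero, and put $b_j=\mu_j\hat v-\int V+\beta_j$. Let $Z_j\ge0$ be smooth functions such that*
$$\int Z_j\,(m_{P+W}-\kappa_j)<0$$
*whenever $W$ is a nonnegative combination of $Z_1,\dots,Z_j$ with $\int W<b_j$. Then*
$$\log\det(P)\le\hat vE_k+\frac1{4\pi}\Big(\epsilon\hat v-\kappa_1\int V-\sum_{j\ge1}(\kappa_{j+1}-\kappa_j)\beta_j\Big).$$

*Proof.* Put $W_0=0$, $w_0=0$ and $w_j=\max(w_{j-1},b_j)$. Obtain $W_j$ from $W_{j-1}$ by adding a nonnegative multiple of $Z_j$ so that $\int W_j=w_j$. This is possible because the hypothesis forces $Z_j\neq0$ when $w_{j-1}<b_j$.

By (1), this step lowers $\log\det$ by at most $\kappa_j(w_j-w_{j-1})/4\pi$. For large $N$ we have $w_N=b_N$, and summation by parts gives
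$$\begin{aligned}\sum_{j\le N}\kappa_j(w_j-w_{j-1})&\le\kappa_Nb_N-\sum_{1\le j<N}(\kappa_{j+1}-\kappa_j)b_j\\&\le\hat v\Big(\epsilon+\int_{\mu_0}^{\mu_N}\kappa(t)\,dt\Big)-\kappa_1\int V-\sum_j(\kappa_{j+1}-\kappa_j)\beta_j .\end{aligned}$$

The function $V+W_N-\mu_N$ has mean zero and $L^1$ norm $O(\mu_N)$. By concavity, (1) and (17),
$$\log\det(P+W_N)\le\log\det(\Delta+\mu_N)+O(\mu_N^{-1/2}).$$
Now let $N\to\infty$. q.e.d.

**5.2.** By (16) with $f=1$, we can take $Z_j=\nu_j$ and $\beta_j=0$. Refining the subdivision, we get
$$\log\det(P)\le\hat vE_k-\frac{\kappa_0}{4\pi}\int V. \tag{18}$$
Here $\int V=\langle P1,1\rangle>0$. The inequalities in i) and ii) follow from the facts on $\hat v$ recalled in §1.1.

Equality in i) forces $k=1$ and $\hat v=2\pi^2$, so $\hat g$ is round. Then $m_L=0$, and by (1) and (2) $L$ is the only maximum.

For iii), write $g=\psi^4\hat g$; here $k=-1$. For $t>0$, the operator $\Delta_g+t$ corresponds to a potential $V$ with $\int V\ge\int|\nabla\log\psi|^2$. Since $\pi_1(M)$ is residually finite, $M$ has finite covers whose injectivity radius tends to infinity. Along them, $\log\det(\Delta_g+t)$ divided by the degree tends to $\log\det^{(2)}(\Delta_g+t)$, by convergence of the heat kernels. We apply (18) on these covers and then let $t\to0$:
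$$\log{\det}^{(2)}(\Delta_g)\le-\frac{\hat v}{6\pi}-\frac1{4\pi}\int|\nabla\log\psi|^2\le-\frac{\mathrm{Vol}(M)}{6\pi}.$$

If equality holds, then $\psi$ is constant and $\hat g$ has least volume among the metrics with $R=-6$. Such a metric is Einstein ([3], Chapter 4), hence has constant curvature. Conversely, the heat kernel of hyperbolic space gives
$$\log{\det}^{(2)}(\Delta+t)=-(1+t)^{3/2}\,\mathrm{Vol}(M)/6\pi$$
for the hyperbolic metric. Together with the convergence along finite covers, this also shows that the constant in ii) is optimal. q.e.d.

## 6. Determinants and Sobolev inequalities.

In this paragraph $C,C_1,C_2$ are absolute constants.

**6.1. Proposition 3.** *For every positive operator $P$ on $(M,\hat g)$ and every smooth $u>0$,*
$$\langle Pu,u\rangle\le C_1\big(\|u\|_{H^1}^2+\|u\|_6^6+c_0-\log\det(P)\big).$$

*Proof.* Fix a smooth nondecreasing function $\Lambda$, equal to $0$ on $[0,1]$ and to $1/2$ on $[2,\infty[$. For $\kappa>0$ let $f_\kappa=(1-\Lambda(u^2/\kappa))^{1/2}$ and
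$$\beta(\kappa)=\int(V-\mu)(1-f_\kappa^2)-|\nabla f_\kappa|^2 .$$
Here $\mu$ corresponds to $\kappa$ when $\kappa>\kappa_0$, and $\mu=0$ when $\kappa\le\kappa_0$.

Take $\beta_j=\beta(\kappa_j)$ and $f_j=f_{\kappa_j}$. Since $f_j\le1$, for any $W\ge0$ we have
$$\langle(P+W-\mu_j)f_j,f_j\rangle\le\int W-b_j .$$
By (16), Lemma 3 applies with $Z_j=\nu_jf_j^2$. When $\kappa\le\kappa_0$ we have $\beta(\kappa)\le\int V$, because $P$ is positive. Refining the subdivision, we obtain
$$\int_0^\infty\beta(\kappa)\,d\kappa\le4\pi\,(c_0-\log\det(P)).$$

At each point of $M$, $\int_0^\infty(1-f_\kappa^2)\,d\kappa$ is a fixed positive multiple of $u^2$. Using (3), we also have
$$\int_0^\infty|\nabla f_\kappa|^2d\kappa\le C|\nabla u|^2,\qquad\int_0^\infty\mu\,(1-f_\kappa^2)\,d\kappa\le u^6+u^2 .$$
This bounds $\int Vu^2$, and the proposition follows. q.e.d.

**6.2.** The infimum defining $Y(P)$ may be taken over smooth $\psi>0$ with $P\psi\ge0$. Indeed, let $f>0$ with $\|f\|_6=1$, and put $\psi=P^{-1}f^5$. The Hölder and Cauchy–Schwarz inequalities give
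$$\frac{\langle P\psi,\psi\rangle}{\|\psi\|_6^2}\le\frac1{\langle P\psi,\psi\rangle}\le\langle Pf,f\rangle .$$

**Proposition 4.** *For every positive operator $P$ there is a smooth $W\ge0$ such that*
$$\det(P)\le C_2\,Y(P)\,\det(P+W)^{1/2}.$$
*In particular, by Theorem 1, $\det(P)\le C\,Y(P)$.*

*Proof.* Choose $\psi>0$ with $P\psi\ge0$ and $\langle P\psi,\psi\rangle\le2Y(P)\|\psi\|_6^2$. For $W\ge0$ let
$$F(W)=\log\det(P+W),\qquad y(W)=\langle(P+W)\psi,\psi\rangle/2\pi,$$
and let $S=\sup F\le c_0$. We scale $\psi$ so that $\log y(0)=F(0)-S-1$. We shall prove
$$\|\psi\|_6^6\le C(1-S). \tag{19}$$
This is enough, for then
$$\det(P)/Y(P)\le\pi^{-1}e^{S+1}\|\psi\|_6^2\le Ce^{S/2},$$
and we may take for $W$ any $W_*\ge0$ with $F(W_*)\ge S-1$.

The largest eigenvalue of $(P+tW)^{-1}W$ is at least $\int W\psi^2/\langle(P+tW)\psi,\psi\rangle$. By (2), $F-\log y$ is therefore concave along each ray $tW$. It equals $S+1$ at the origin, and is at most $S$ where $y=1$. Hence
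$$F\le S+1-y+\log y\qquad\text{when }y\ge1. \tag{20}$$

Fix a smooth nondecreasing function $\Lambda$, equal to $1$ on $[0,2]$ and to $\sqrt2$ on $[5,\infty[$, with $2t\Lambda'\le\Lambda$. Put $\Gamma=(\Lambda-2t\Lambda')^2-1$. For all $T>0$,
$$\int_0^T\Gamma\,\frac{dt}{t^2}=\int_0^T2\Lambda'(2t\Lambda'-\Lambda)\frac{dt}t-\frac{\Lambda(T)^2-1}T\le0. \tag{21}$$
Let $f_\kappa=\Lambda(\psi^2/\kappa)$ and
$$\beta^0(\kappa)=\int\mu\,(f_\kappa^2-1)-\Gamma(\psi^2/\kappa)\,|\nabla\log\psi|^2 .$$
By (3) and (21),
$$\int_{\kappa_0}^\infty\beta^0(\kappa)\,d\kappa\ge\frac13\int(\psi^2/5-\kappa_0)_+^3. \tag{22}$$

Choose a subdivision of mesh at most $\min\psi^2$, with $\epsilon\hat v\le1$, whose Riemann sum for $\beta^0$ is within $1$ of the integral. Write $f_j=f_{\kappa_j}$. With a partition of unity, split
$$\nu_jf_j^2=Z_j+Z_j',$$
where $Z_j\ge0$ is supported in $\{\psi^2\le2\kappa_j\}$ and $Z_j'\ge0$ in $\{\psi^2\ge\kappa_j\}$. Only finitely many $Z_j'$ are nonzero.

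By (20), $F+y/2$ has a maximum on the cone generated by $W_*$ and the $Z_j'$, say at $\overline W$. This maximum is at least $S-1$, so (20) gives $y(\overline W)\le9$ and $F(\overline W)\ge S-6$. Put $\overline P=P+\overline W$. By (1), the first order condition at the maximum is $\int Z_j'(m_{\overline P}-\psi^2)\ge0$. Since $m$ increases with the potential, it follows that
$$\int Z_j'\,(m_{\overline P+W}-\kappa_j)\ge0\qquad\text{for all }W\ge0. \tag{23}$$

Let $U=\overline P\psi/\psi\ge0$. Then $\int U\psi^2\le18\pi$, and for all $f$
$$\langle\overline Pf,f\rangle=\int\psi^2|\nabla(f/\psi)|^2+Uf^2 .$$
We apply Lemma 3 to $\overline P$, with $\beta_j=\beta^0(\kappa_j)-\int U(f_j^2-1)$. If $W$ is a combination of $Z_1,\dots,Z_j$, then $f_j=1$ on its support, so that
$$\langle(\overline P+W-\mu_j)f_j,f_j\rangle=\int W-b_j .$$
The hypothesis of the lemma thus follows from (16) and (23).

As $\sum(\kappa_{j+1}-\kappa_j)(f_j^2-1)\le\frac32\psi^2$, the terms containing $U$ contribute a bounded amount. With (22) we get
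$$S\le C-\frac1{12\pi}\int(\psi^2/5-\kappa_0)_+^3 .$$
By (18) and §1.1, $\hat v\le C(1-S)$. These two inequalities imply (19). q.e.d.

## 7. Proof of Theorem 2.

**7.1.** We first construct a good metric in the conformal class. Constants may now depend on $\varepsilon$, and on nothing else.

We have $Y(\Delta_g+t)\le t\,\mathrm{vol}(g)^{2/3}$, and $\det(\Delta_g+t)/t\to\det'(\Delta_g)$ as $t\to0$. By Proposition 4, under either hypothesis of Theorem 2 there is a positive operator $P$ with $\log\det(P)\ge-A$, for some constant $A$. By Proposition 4 again, $Y(P)\ge a$ for some constant $a>0$. By (18) and §1.1, $\hat v$ is bounded.

Choose successively $t>0$, an integer $N$, and $\delta>0$ with
$$8C_1t^2=a,\qquad tNa>2C_1(c_0+A),\qquad\delta\le N^{-4},\qquad(1+C_1)\delta\le a/4 .$$

For a smooth $\chi\ge1$ put $L_\chi=L+2\chi^4$. Since $R\ge-6$,
$$\langle L_\chi f,f\rangle\ge\int|\nabla f|^2+\chi^4f^2 .$$
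Start with $\chi_0=1$. If $Y(L_{\chi_{i-1}})<\delta$, use §6.2 to choose $f_i>0$ with
$$\|f_i\|_6=1,\qquad L_{\chi_{i-1}}f_i\ge0,\qquad\langle L_{\chi_{i-1}}f_i,f_i\rangle<\delta,$$
and put $\chi_i=\chi_{i-1}+f_i$. By induction, $L_{\chi_i}\chi_i\ge0$.

Suppose this can be done $N$ times. Then $\|f_j\|_{H^1}^2\le\delta$, and $\int f_i^4f_j^2\le\delta$ for $i<j$. By Hölder's inequality, $\int f_i^2f_j^2f_l^2\le\delta^{1/2}$ unless $i=j=l$. Hence $u=(t\sum f_i^2)^{1/2}$ satisfies
$$\|u\|_{H^1}^2\le tN\delta,\qquad\|u\|_6^6\le2t^3N,\qquad\langle Pu,u\rangle\ge\int Vu^2\ge tN(a-\delta).$$
Proposition 3 then gives $tNa/2\le C_1(c_0+A)$, a contradiction.

The process therefore stops at a function $\chi$ with
$$\|\chi\|_6\le\hat v^{1/6}+N,\qquad L_\chi\chi\ge0,\qquad Y(L_\chi)\ge\delta .$$
The metric $32\chi^4\hat g$ satisfies, for some $B=B(\varepsilon)$ and all $f$,
$$R\ge-\tfrac12,\qquad\mathrm{vol}\le B,\qquad\|f\|_6^2\le B\int4|\nabla f|^2+(R+\tfrac12)f^2. \tag{24}$$

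**7.2.** We run the Ricci flow with surgery from this metric for $0\le t\le1$. The initial curvature is not controlled, so we must keep track of the constants. We use the following facts from Perelman's work [17], [18]; detailed accounts are in [8] and [12].

a) ([18] §§4–5.) For every small enough $\rho>0$, and every small enough surgery parameter, the flow exists. How small these must be depends on the initial metric. The flow satisfies $R\ge-1/2$, $\mathrm{vol}\le e^{1/2}B$ and the Hamilton–Ivey pinching estimate. Initially $R<\rho^{-2}$.

Each point with $R\ge\rho^{-2}$ has a canonical neighbourhood. This is a neck, a cap, a component diffeomorphic to $S^3$ or $\mathbb RP^3$, or an almost round component. At such points $|\nabla R|/R^{3/2}$ and $|\partial_tR|/R^2$ are universally bounded.

Surgeries and removals of components occur only where $\rho^2R$ is as large as we wish. The manifold $M$ is the connected sum of the components at time $1$, of the removed components, and of copies of $S^2\times S^1$ and $\mathbb RP^3$.

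b) ([17] §7, [18] §§5.2–5.3, [8] §§78–79.) Fix $\rho_1>0$ and take the surgery parameter small enough. Call a ball $B(x,t_0,r)$ *admissible* if $\rho_1\le r\le\sqrt{t_0}$, and if during $[t_0-r^2,t_0]$ it meets no surgery and has $|Rm|\le r^{-2}$.

For such a ball, let $l$ be the reduced distance from $(x,t_0)$ to time $0$. Then $\min l\le3/2$. On $\{l<5\}$ the minimizing curves avoid the surgeries, $l$ is locally Lipschitz, and $u=e^{-l/2}$ satisfies weakly
$$4\Delta u+Ru\le(3-l)\,u/t_0. \tag{25}$$
A lower bound for $t_0^{-3/2}\int_{l<4}e^{-l}$ gives a lower bound for $r^{-3}\,\mathrm{vol}\,B(x,t_0,r)$.

c) For every $\varkappa>0$ there is $K=K(\varkappa)$ with the following property. Suppose that every admissible ball has volume at least $\varkappa r^3$, and that $\rho_1/\rho$ and the surgery parameter are small enough. Then every point with $t\ge1/2$ and $R\ge K$ has a canonical neighbourhood.

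Statement c) is [17] Theorem 12.1 for flows with surgery. It is established in the proof of [18] Proposition 6.3(b) ([8] §84), where the local hypotheses serve only to provide noncollapsing. In that blow-up argument a point without a canonical neighbourhood has $R<\rho^{-2}$. The rescaled limits therefore see neither the surgeries nor the scale $\rho_1$.

**7.3.** We show that the hypothesis of c) holds with $\varkappa$ depending only on $B$. In the situation of b), the bound $R\ge-1/2$ gives $l\ge-1/6$. Multiply (25) by $w=(u-e^{-2})_+$, which is not identically zero, and integrate. By (24),
$$B^{-1}\|w\|_6^2\le\frac1{t_0}\int\Big(\frac72-l\Big)uw\le\frac C{t_0}\int w^2\le\frac C{t_0}\,\mathrm{vol}\{l<4\}^{2/3}\,\|w\|_6^2 .$$
In the middle we used that $u\le Cw$ where $l\le7/2$. Hence $\mathrm{vol}\{l<4\}\ge(t_0/CB)^{3/2}$, and b) gives $\varkappa=\varkappa(B)$. So $K$ also depends only on $B$.

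**7.4.** Consider first the components at time $1$ which contain a point with $R\le K$. Given $K'\ge K$, statement c), the derivative bounds and pinching provide an admissible ball of definite size around each point with $R\le K'$. By Shi's estimates and §7.3, the curvature, its derivatives and the inverse injectivity radius are bounded at these points in terms of $B$ and $K'$.

For a suitable $K'=K'(K)$, the rest of these components lies in disjoint tubes $S^2\times I$ and caps $B^3$ or $\mathbb RP^3\setminus B^3$. These are bounded by central spheres of necks with $R\le K'$ ([18] §3; [12], Appendix). We remove the tubes and caps, and fill the spheres with standard balls.

The result has bounded curvature and volume, and injectivity radius bounded below. By Cheeger's finiteness theorem it has boundedly many components, each taken from a finite list. Their possible connected sums, together with $S^3$, form the set $\mathcal M$.

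**7.5.** The other components at time $1$ are covered by canonical neighbourhoods. So is each removed component just before its removal. Each of them is thus $S^3$, $\mathbb RP^3$, $\mathbb RP^3\#\mathbb RP^3$, $S^2\times S^1$, or an almost round $S^3/\Gamma$. It remains to bound $|\Gamma|$ when $|\Gamma|>2$.

If $\min R>2\rho^{-2}$ on such a component, follow it backwards in time. As long as this inequality holds, the component is covered by canonical neighbourhoods. Its topology forces it to be almost round, so it contains no surgery cap. Since $R<\rho^{-2}$ initially, we reach a time at which $\min R=2\rho^{-2}$.

In all cases we obtain a time at which the component is almost round and $\min R\le2\rho^{-2}$. By the derivative bounds of a) or c), it then contains an admissible ball of radius comparable to $R^{-1/2}$. Its whole volume is at most $CR^{-3/2}/|\Gamma|$. By §7.3, $|\Gamma|\le C/\varkappa$.

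Up to diffeomorphism there are only finitely many space forms with $|\Gamma|$ bounded, which gives the last assertion of the theorem. q.e.d.

## 8. Flat bundles.

As in [7] §5, equip the trivial flat line bundle with the metric $e^\varphi$. Let $\Delta_\varphi=d^*d$ be the corresponding Laplace operator on functions. On the circle, Gillet and Soulé showed that $\det'(\Delta_\varphi)\ge\det'(\Delta_0)$. In dimension three the bound goes in the direction of their holomorphic conjecture.

**Corollary.** *There is an absolute constant $C$ such that, for every $(M,g)$ and every smooth $\varphi$,*
$${\det}'(\Delta_\varphi)\le C\,\mathrm{vol}(M,g)^{2/3}.$$
*Along any sequence of pairwise non-diffeomorphic closed orientable prime three-manifolds,*
$$\sup_{g,\varphi}\ {\det}'(\Delta_\varphi)\,\mathrm{vol}(M,g)^{-2/3}\longrightarrow0 .$$

*Proof.* Multiplication by $\psi=e^{\varphi/2}$ conjugates $\Delta_\varphi$ to an operator $P_0=\Delta+V$ with $P_0\psi=0$. By Hölder's inequality,
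$$Y(P_0+t)\le t\,\|\psi\|_2^2/\|\psi\|_6^2\le t\,\mathrm{vol}(M,g)^{2/3}.$$
Moreover $\det(P_0+t)/t\to\det'(\Delta_\varphi)$ as $t\to0$. By Proposition 4 there is a positive operator $P$ on $(M,g)$ with
$${\det}'(\Delta_\varphi)\,\mathrm{vol}(M,g)^{-2/3}\le2C_2\det(P)^{1/2}.$$
Now apply Theorems 1 and 2. q.e.d.

We have not determined the best constant $C$. The method uses the positivity of Green functions, and does not cover general flat bundles.
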